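\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title{\textbf{The first-order phase transition of the Potts model on the Lobachevsky plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $Q\geq3$ the $Q$-state Potts model has a first-order phase transition on every periodic tessellation of the Lobachevsky plane. The spontaneous magnetization jumps at the critical temperature. Moreover, on a whole interval of temperatures the $Q$ ordered pure states coexist with a disordered one, as they do on a Cayley tree.
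\end{abstract}

\section{Introduction}

A lattice model on a tessellation $\cL_{p,q}$ of the Lobachevsky plane $\cL$ is expected to behave much as it does on a Cayley tree, since on both graphs the boundary of a ball is comparable with its volume. On a tree one finds the pure states by solving a recursion. The cycles of $\cL_{p,q}$ destroy the recursion, so each instance of the analogy needs its own proof. For the low-temperature Ising model several are known. Series and Sinai \cite{SS} built states with one rigid interface. Gandolfo, Ruiz and Shlosman \cite{GRS}, guided by the analogy, built states with a positive density of interfaces. Uncountable families of pure interface states were obtained in \cite{DCL,V}.

A more delicate test is the order of the phase transition in the $Q$-state Potts model. On the square lattice the transition is continuous for $Q\leq4$ \cite{DST} and discontinuous for $Q>4$ \cite{DGHMT}. On a Cayley tree it is discontinuous as soon as $Q>2$, and the ordered and disordered phases then coexist on an interval of temperatures \cite{CCST,Ha}. H\"aggstr\"om, Jonasson and Lyons \cite{HJL} took up the question for nonamenable graphs and left it open. Hutchcroft \cite{H2} proved continuity for $Q=2$ on unimodular nonamenable transitive graphs, and recorded the expectation that on nonamenable transitive graphs the transition is discontinuous for all $Q>2$. On the Lobachevsky plane a discontinuity is seen numerically for $Q=3$ \cite{GKUN}, but the rigorous results on coexistence \cite{J,HJL} require $Q$ to be large. The standard proofs of first-order transitions use a large $Q$ \cite{KS}, a large dimension \cite{BC} or an exact solution \cite{DGHMT}. None of these is available for the three-state model on, say, $\cL_{3,7}$.

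Here we show that the tree picture is correct for every $Q\geq3$ and every periodic tessellation of $\cL$, in particular for every $\cL_{p,q}$ with $1/p+1/q<1/2$. Let $\beta_c$ be the inverse temperature at which uniqueness of the Gibbs state is lost. Our main result, Theorem \ref{main}, states that \textit{the spontaneous magnetization is positive at $\beta_c$, and that on an interval $[\beta_c,\beta_*)$ the $Q$ ordered pure states coexist with a disordered pure state of finite susceptibility.} The random-cluster model with non-integer $Q>2$, and nonplanar graphs, are not covered by our proof.

The reason for the jump is that flux lines can branch. In the high-temperature expansion a correlation between two spins is carried by a line of $\mathbb{Z}_Q$-valued flux, and three such lines can meet at a point precisely when $Q\geq3$. Suppose that the susceptibility $\chi$ became large while the Gibbs state is still unique. We show that the lines of size at most $C\chi$ then have total weight of order $\chi$. In $\cL$ they can be assembled into large trees without intersections, at a bounded cost per branching. In a magnetic field $h=C\chi^{-2}$, a gas of such trees raises the pressure by an amount of order $h$. So an arbitrarily weak field produces a magnetization of order one, and this turns out to be incompatible with uniqueness.

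Several ingredients come from Bernoulli percolation. Lemma \ref{hull} is a planar form of the supporting hyperplane theorem in \cite{H1}. Dual paths were used to control percolation on $\cL$ in \cite{BS,La,Sc}, and the homology of closed surfaces in \cite{DZ}. Lemma \ref{ancona} gives analogues of Ancona's inequality \cite{A,GL} and of the tree-graph inequality \cite{AN}. The usual proof of the latter needs the van den Berg--Kesten inequality, which our model lacks.

Section 2 contains the geometry. In Section 3 we state the theorem and estimate connection probabilities. Section 4 constructs the gas of trees, and Section 5 completes the proof.

\section{Half-planes and ports}

A \textbf{periodic tessellation} is a locally finite graph $G=(V,E)$ drawn in $\cL$ with geodesic edges, whose faces are compact polygons, and which is invariant under a discrete cocompact group $\Gamma$ of isometries. Passing to a subgroup of finite index, we assume that $\Gamma$ is the fundamental group of a closed orientable surface. Then no element other than $1$ preserves a finite nonempty set. We take the curvature to be $-1$, write $d$ for the distance in $\cL$, and let $D$ bound the diameters of the faces. For a subgraph $K$, $|K|$ is its number of vertices. Positive constants $c,C$ change from line to line. They depend only on $G$, on $Q$, and on choices fixed once and for all.

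We use two facts of hyperbolic trigonometry.
\begin{itemize}
\item[(T1)] If a half-plane is at distance $1$ from a geodesic, its orthogonal projection on that geodesic lies within distance $1$ of the foot of the common perpendicular.
\item[(T2)] If a triangle $XYZ$ has an angle at least $\pi/2$ at $Y$, then $d(X,Z)\geq d(X,Y)+d(Y,Z)-\log4$.
\end{itemize}

\begin{lemma}\label{move}
Fix a closed half-plane $A$ and a point $o$. There is $\rho$ such that every half-plane within distance $2$ of a point $z$ contains a translate $\gamma A$, $\gamma\in\Gamma$, with $d(\gamma o,z)\leq\rho$.
\end{lemma}

\begin{proof}
Let $A'$ be a half-plane. The pairs of fixed points of elements of $\Gamma$ are dense among pairs of points of the absolute. Choose an element whose attracting point is inside the arc of $A'$ and whose repelling point is outside the closed arc of $A$. A high power of it maps $A$ into $A'$, and into all half-planes close to $A'$. By cocompactness we may keep $z$ in a compact set. Shrinking $A'$ if necessary, we may assume that its boundary line is within distance $2$ of $z$. Such half-planes form a compact family, so finitely many elements $\gamma$ suffice.
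\end{proof}

\begin{lemma}\label{hull}
For every finite nonempty $K\subset V$ there are at least $c|K|$ half-planes, disjoint from each other and from $K$, each within distance $2$ of $K$.
\end{lemma}

\begin{proof}
Let $\hat K$ be the convex hull of the unit discs centered at the points of $K$. Its area is at least $c|K|$. Its boundary is a $C^1$ curve made of geodesic segments and of arcs of the unit circles. By the Gauss--Bonnet formula the total curvature of this curve exceeds the area of $\hat K$, while one circle contributes at most $2\pi\cosh1$. Hence at least $c|K|$ circles touch $\partial\hat K$. With a smaller $c$, we can choose at least $c|K|$ points of contact $z_j$ at mutual distances greater than $4$.

Let $A_j$ be the half-plane, facing away from $\hat K$, whose boundary meets the outer normal at $z_j$ orthogonally at distance $1$. Let $u\in A_j$, and let $u'$ be its projection on the tangent line at $z_j$. By (T1), $d(u',z_j)\leq1$. For $z\in\hat K$ the triangle $uu'z$ has an angle at least $\pi/2$ at $u'$, so by (T2)
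\[
d(u,z)\geq d(u,z_j)+d(z_j,z)-4 .
\]
If $u\in A_i\cap A_j$, we add this inequality for $z=z_i$ to the one with $i,j$ exchanged, and get $d(z_i,z_j)\leq4$. Thus $i=j$.
\end{proof}

Fix $g\in\Gamma$, $g\neq1$. Let $\pi$ be the subgraph formed by the boundaries of the closed faces which meet the axis of $g$. It is connected and $g$-invariant. Fix a vertex $o$ of $\pi$, and an open half-plane $H$ which is disjoint from $\pi$ and whose closed arc contains neither end of the axis. Put $U=\cL\smallsetminus H$. Let $B$ be the set of vertices within graph distance $R$ of $o$, where $R$ is given by the next lemma.

\begin{definition}
An element $\gamma\in\Gamma$ is a \textbf{port} of a finite set $K\subset V$ if $K\subset\gamma H$ and $K\cap\gamma B\neq\varnothing$. Two elements $\gamma,\gamma'$ are \textbf{separated} if $\gamma(U\cup B)\cap\gamma'(U\cup B)=\varnothing$.
\end{definition}

\begin{lemma}\label{ports}
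If $R$ is large enough, the following holds for every finite nonempty $K\subset V$.

\textbf{1.} The set $K$ has at least $c|K|$ ports, and at least $c|K|^2-C|K|$ ordered pairs of separated ports.

\textbf{2.} There are at least $c|K|$ elements $\gamma$ with $d(\gamma o,K)\leq C$, for which the half-planes $\gamma H$ are disjoint from each other and from $K$.
\end{lemma}

\begin{proof}
Take $\lceil c|K|\rceil$ half-planes from Lemma \ref{hull}, and use Lemma \ref{move} to put a translate of the closure of $H$ in each. This gives part 2. Translates of $U$ give instead $\lceil c|K|\rceil$ ports $\gamma$ with disjoint half-planes $\gamma U$. A ball $\gamma B$ meets a bounded number of disjoint half-planes and a bounded number of balls $\gamma'B$. So at most $C|K|$ pairs of these ports fail to be separated.
\end{proof}

The set $H\cup B$ has a bounded projection on the axis of $g$. Replacing $g$ by a power, we therefore arrange that
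\begin{equation}\label{slots}
\text{the sets }g^i(H\cup B),\ i\in\mathbb{Z},\text{ are pairwise disjoint.}
\end{equation}

Finally, $\Gamma$ is residually finite. Hence every subgroup of finite index contains normal subgroups $\Gamma_n$ of $\Gamma$, of finite index $N_n$, such that the injectivity radius of the surface $S_n=\Gamma_n\backslash\cL$ tends to infinity. The graph $G_n=\Gamma_n\backslash G=(V_n,E_n)$ has at most $CN_n$ vertices and edges, and the genus of $S_n$ is at least $N_n+1$.

\section{Ordered and disordered states}

\subsection{The model and the main result}

The Potts model on $G$ has spins $\sigma_x\in\mathbb{Z}_Q$ and the formal Hamiltonian
\[
\mathcal{H}(\sigma)=-\sum_{xy\in E}\mathbf{1}[\sigma_x=\sigma_y].
\]
Let $\langle\cdot\rangle^a_\beta$ be the Gibbs state with the constant boundary condition $a\in\mathbb{Z}_Q$, and $\langle\cdot\rangle^f_\beta$ the one with the free boundary condition. The spontaneous magnetization and the susceptibility of the free state are
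\[
m^*(\beta)=\frac{Q\langle\mathbf{1}[\sigma_o=a]\rangle^a_\beta-1}{Q-1},\qquad
\chi(\beta)=\max_x\sum_y\frac{Q\langle\mathbf{1}[\sigma_x=\sigma_y]\rangle^f_\beta-1}{Q-1}.
\]
The Gibbs state is unique if and only if $m^*(\beta)=0$. Both of the following thresholds lie in $(0,\infty)$:
\[
\beta_c=\inf\{\beta:m^*(\beta)>0\},\qquad\beta_*=\sup\{\beta:\chi(\beta)<\infty\}.
\]

\begin{theorem}\label{main}
Let $G$ be a periodic tessellation of the Lobachevsky plane, and let $Q\geq3$ be an integer.

\textbf{1.} The disordered phase persists beyond the critical point: $\beta_*>\beta_c$.

\textbf{2.} The transition is discontinuous: $m^*(\beta_c)>0$.

\textbf{3.} For every $\beta\in[\beta_c,\beta_*)$ the states $\langle\cdot\rangle^a_\beta$, $a\in\mathbb{Z}_Q$, and $\langle\cdot\rangle^f_\beta$ are $Q+1$ distinct pure Gibbs states.
\end{theorem}

We work with the random-cluster representation. Put
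\[
v=e^\beta-1,\qquad\lambda=\frac{v}{v+Q}.
\]
On a finite graph, a set $\omega$ of open edges has probability proportional to $v^{|\omega|}Q^{k(\omega)}$, where $k(\omega)$ is the number of clusters. We denote this measure by $\phi_\Lambda$ for a finite subgraph $\Lambda\subset G$, all other edges being closed, and by $\phi_n$ for $G_n$. The free and wired measures on $G$ are $\phi^f$ and $\phi^w$. A subscript $\beta$ is added when needed. The cluster of $x$ is $K_x$. A dual path is a sequence of faces in which consecutive ones share a closed edge.

The following facts are standard, see \cite{G,HJL,Ly}. The measures have the FKG and domain Markov properties, and they increase with $\beta$ and with the boundary condition. Given all other edges, an edge is open with probability $\lambda$ or $v/(v+1)$. The measures $\phi^f,\phi^w$ are $\Gamma$-invariant and tail trivial, and $\phi^w_\beta$ is right-continuous in $\beta$. One has $m^*=\phi^w(|K_o|=\infty)$ and $\chi=\max_x\phi^f[|K_x|]$. If $m^*=0$, then $\phi^f=\phi^w$, and $\phi_n$ converges locally to this measure.

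In these terms, Theorem \ref{main} implies that the wired percolation threshold is strictly smaller than the free one, and that the wired measure percolates at its threshold. For the free measure the opposite is known, and we shall use it.

\begin{theorem}\label{hjl}
(see \cite[Theorem 3.1]{HJL}) On a quasi-transitive nonamenable unimodular graph, such as $G$, the free random-cluster measure with $Q\geq1$ has no infinite cluster at its percolation threshold.
\end{theorem}

For a finite connected subgraph $K$, let $E(K)$ be its set of edges and $\bar E(K)$ the set of all edges with an endpoint in $K$. Write $\phi(K)$ for the probability that $K$ is a cluster. For $\phi=\phi_\Lambda$, closing the edges of $K$ gives
\begin{equation}\label{cluster}
\phi(K)=v^{|E(K)|}Q^{1-|K|}\,\phi\big(\bar E(K)\text{ is closed}\big).
\end{equation}

\subsection{Barriers}

For an open half-plane $A$, let $E(A)$ be the set of edges contained in $A$. For a finite $F\subset E(A)$ we define two random-cluster measures on $F$. In $\psi^f_{A,F}$ the rest of $E(A)$ is closed, and the vertices incident to edges outside $E(A)$ are wired together. In $\psi^w_{A,F}$ all vertices incident to edges outside $F$ are wired together. Let $\psi^f_A,\psi^w_A$ be the monotone limits as $F\uparrow E(A)$, with the edges outside $E(A)$ regarded as open. Given the edges outside $E(A)$, the law of $\phi_\Lambda$ on $E(A)$ is dominated by $\psi^f_A$, and that of $\phi^w$ by $\psi^w_A$.

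Let $A_+,A_-$ be the two open half-planes bounded by the axis of $g$.

\begin{lemma}\label{dual}
There are $\beta_1>\beta_c$ and $A\in\{A_+,A_-\}$ such that, at $\beta_1$, the measure $\psi^f_A$ has an infinite dual cluster with positive probability. If $m^*(\beta_c)=0$, the same is true for $\psi^w_A$.
\end{lemma}

\begin{proof}
Since $\Gamma$ has first Betti number at least $4$, it maps onto $\mathbb{Z}$ with $g$ in the kernel. So for every $m$ there is a subgroup $\Gamma'\ni g$ of index $m$. The edges of $\Pi=\Gamma'\pi$ form a bounded number of $\Gamma'$-orbits, and thus have density at most $C/m$. When $\Pi$ is open, a face meeting the axis is an isolated dual vertex, and every other dual cluster stays in $A_+$ or in $A_-$. Moreover, a vertex of $A_\pm$ incident to an edge outside $E(A_\pm)$ belongs to $\pi$. Hence opening $\pi$ produces the wiring used in $\psi_{A_\pm}$.

\textbf{The free case.} Let $\beta>\beta_c$, and suppose that all dual clusters are finite under both $\psi^f_{A_+}$ and $\psi^f_{A_-}$. We show that $\beta-\beta_c\geq c$.

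Take $\Gamma_n\subset\Gamma'$. For $\omega\subset E_n$ let $b(\omega)=|\omega|-|V_n|+k(\omega)$ be the dimension of its cycle space, and $k^*(\omega)$ the number of dual clusters on $S_n$. Set
\[
Z_n=\sum_\omega(v/Q)^{|\omega|}Q^{b(\omega)},\qquad Z_n'=\sum_\omega(v/Q)^{|\omega|}Q^{k^*(\omega)}.
\]
The first weights define $\phi_n$. The second define a measure $\phi_n'$, whose dual is a random-cluster measure on the dual graph. In an embedded disc both measures lie between the free and wired measures of that disc; for $\phi'_n$ this is planar duality. The same is true with $\Pi$ forced to be open in all these measures.

The $\beta$-derivative of $\log(Z_n/Z'_n)$ equals $\frac{v+1}{v}\big(\phi_n[|\omega|]-\phi_n'[|\omega|]\big)$. It is at most $|E_n|$ in absolute value. Below $\beta_c$ it is $o(N_n)$, because there $\phi^f=\phi^w$. At $\beta=0$ we have $Z_n/Z_n'=1/Q$. Hence
\begin{equation}\label{up}
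\limsup_n N_n^{-1}\log(Z_n/Z_n')\leq C(\beta-\beta_c).
\end{equation}

For a lower bound, map the cycle space of $\omega$ to $H_1(S_n;\mathbb{R})$. The kernel is spanned by the boundaries of the dual clusters and has dimension $k^*(\omega)-1$. By Poincar\'e--Lefschetz duality, the image is the orthogonal complement of the classes of the dual cycles with respect to the intersection form. Fix $s$. For large $n$, the dual clusters with at most $s$ faces carry no homology. Let $I_s$ be the number of dual edges in the remaining ones. Then
\[
b(\omega)-k^*(\omega)\geq2N_n-I_s(\omega).
\]
Now condition $\phi_n'$ on the image of $\Pi$ being open. For each $F$ and all large $n$, the lift of this measure dominates $\psi^f_{A_\pm,F}$ on $F$. There are finitely many $\Gamma'$-orbits of faces. So our assumption gives $\phi'_n[I_s\mid\Pi\text{ open}]\leq N_n$, if $s$ and then $n$ are large. By Jensen's inequality,
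\[
Z_n/Z_n'=\phi_n'\big[Q^{b-k^*}\big]\geq\phi_n'(\Pi\text{ open})\,Q^{N_n}\geq\lambda^{CN_n/m}Q^{N_n}.
\]
Since $m$ is arbitrary, (\ref{up}) yields $C(\beta-\beta_c)\geq\log Q$.

\textbf{The wired case.} Suppose that for every $\beta>\beta_c$ all dual clusters are finite under both $\psi^w_{A_\pm}$. Let $\mu$ be the wired measure on $G$ with $\Pi$ forced to be open. It is $\Gamma'$-invariant and dominates $\psi^w_{A_\pm}$ on $E(A_\pm)$, so its dual clusters are finite. Hence every bounded set is surrounded by an open circuit.

Fix $s$, and keep only the open clusters of diameter greater than $s$. They still contain circuits around every bounded set, so they partition the faces into finite classes. By the isoperimetric inequality in $\cL$, a class of $j$ faces has at least $cj$ boundary edges. The mass-transport principle \cite{BLPS} shows that the edges kept have mean density at least $c_0>0$, where $c_0$ does not depend on $s,m,\beta$.

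On the other hand, $m^*(\beta_c)=0$. We can therefore choose $s$, then $\rho$, then $\beta>\beta_c$ with the following property: under the wired measure in the ball of radius $\rho$ around any edge, that edge is kept with probability less than $c_0/2$. The same bound holds under $\mu$ whenever the ball avoids $\Pi$. The other edges have density less than $c_0/2$ when $m$ is large. This is a contradiction.
\end{proof}

Fix $\beta_1$ as in the lemma, and fix $\beta_0$ with $0<\beta_0<\min(\beta_c,\beta_*)$. We call $\phi$ \textbf{admissible} if $\beta\in[\beta_0,\beta_1]$ and one of the following holds:
\begin{itemize}
\item $\phi=\phi_\Lambda$, where $\Lambda$ consists of the boundaries of the faces meeting a disc;
\item $m^*(\beta_c)=0$ and $\phi=\phi^w$.
\end{itemize}

Given a geodesic, let $t(u)$ be the arclength coordinate of the projection of a point $u$ on it. A set $\{s<t<s+r\}$ will be called a \textbf{strip} of width $r$. A path crosses it if it meets both $\{t\leq s\}$ and $\{t\geq s+r\}$.

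\begin{lemma}\label{barrier}
There are $r\geq2$ and $c>0$ with the following property. For each strip of width $r$ there is an event, called its \textbf{barrier}, which depends only on the edges contained in the strip, and on which no open path crosses the strip. Under every admissible $\phi$, its conditional probability given all the other edges is at least $c$.
\end{lemma}

\begin{proof}
Let $z$ be the point of the geodesic with $t(z)=s+r/2$. Consider the two half-planes at distance $1$ from the geodesic, on opposite sides, whose common perpendiculars with it end at $z$. By (T1) they lie in $\{|t-t(z)|\leq1\}$. By Lemma \ref{move} each contains a translate $\gamma A$ of the half-plane of Lemma \ref{dual}, with $d(\gamma o,z)\leq C$.

Given the edges outside $\gamma A$, with probability at least $c$ an infinite self-avoiding dual path, crossing only edges of $E(\gamma A)$, starts from a specified face within distance $C$ of $z$. Require this on both sides, and close a bounded number of edges to join the two starting faces. The resulting dual curve stays in $\{|t-t(z)|\leq C\}$, and its two ends go to infinity on opposite sides of the geodesic. For large $r$ it separates the two sides of the strip.
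\end{proof}

\subsection{Connection probabilities}

Let $\phi$ be admissible, and put $\tau(x,y)=\phi(x\lr y)$. When $\phi=\phi_\Lambda$, we consider only vertices of $\Lambda$ and points of their convex hull. Such a point $z$ is within distance $2D$ of a vertex, and as an argument of $\tau$ it stands for a nearest vertex. Vertices at a bounded distance are joined by a path of bounded length, also in $\Lambda$. So the FKG inequality gives
\begin{equation}\label{shift}
\tau(x,y)\leq C(\rho)\,\tau(x,y')\qquad\text{if }d(y,y')\leq\rho.
\end{equation}

\begin{lemma}\label{ancona}
For every admissible $\phi$,
\begin{align}
\tau(x_1,x_2)&\leq C\,\tau(x_1,z)\,\tau(z,x_2)\qquad\text{for }z\in[x_1,x_2],\label{two}\\
\phi(x_1\lr x_2\lr x_3)&\leq C\sum_{y}\tau(x_1,y)\,\tau(x_2,y)\,\tau(x_3,y).\label{three}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Take a geodesic through a vertex $x$, with $t(x)=0$, and let $z_s$ be its point with coordinate $s\geq0$. Let $\cA_s$ be the event that an open path from $x$ meets $\{t\geq s\}$. We claim that
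\begin{equation}\label{hit}
\phi(\cA_s)\leq C\,\tau(x,z_s).
\end{equation}
For $s\leq D+1$ this follows from (\ref{shift}). Otherwise put $s'=s-D-1$, and consider the first point of the path on the line $\{t=s\}$. By (\ref{shift}), the probability that there is a path for which this point is within distance $\rho$ of $z_s$ is at most $C(\rho)\tau(x,z_s)$.

Let $t'$ be the coordinate of the projection on the line $\{t=s\}$, with $t'(z_s)=0$. In the remaining case the path goes from $t'=0$ to $|t'|>\rho$. It therefore crosses $\lfloor(\rho-1)/r\rfloor$ prescribed disjoint strips in $\{t'>1\}$, or as many in $\{t'<-1\}$. The event $\cA_{s'}$ also occurs. It depends only on edges in $\{t\leq s-1\}$, and by (T1) this half-plane is disjoint from all these strips. By Lemma \ref{barrier},
\[
\phi(\cA_s)\leq C(\rho)\,\tau(x,z_s)+2(1-c)^{\lfloor(\rho-1)/r\rfloor}\phi(\cA_{s'}).
\]
Also $\tau(x,z_{s'})\leq C\tau(x,z_s)$, with $C$ independent of $\rho$. For a large fixed $\rho$, the ratio $\alpha_s=\phi(\cA_s)/\tau(x,z_s)$ thus satisfies $\alpha_s\leq C(\rho)+\alpha_{s'}/2$. This proves (\ref{hit}).

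\textbf{Step 2.} Let $\cA$ be the event that some path from a given family of finite paths in $\{t\geq r\}$ is open. Let $\cA'$ depend on the edges contained in $\{t\leq0\}$. We claim that
\begin{equation}\label{decouple}
\phi(\cA\cap\cA')\leq C\,\phi(\cA)\,\phi(\cA').
\end{equation}
Let $\mathcal{K}$ be the union of the clusters of all vertices in $\{t\leq0\}$, and $\mathcal{B}$ the event that $\mathcal{K}$ avoids $\{t\geq r\}$. Lemma \ref{barrier} gives $c\,\phi(\cA\cap\cA')\leq\phi(\cA\cap\cA'\cap\mathcal{B})$. The event $\cA'\cap\mathcal{B}$ is determined by $\mathcal{K}$. All edges leaving $\mathcal{K}$ are closed, so given $\mathcal{K}$ the law of the edges not touching it is dominated by $\phi$. (For $\phi^w$, condition also on the exterior of a large box, compare with the wired measure of the box, and let the box grow.) This proves (\ref{decouple}).

\textbf{Step 3.} For (\ref{three}), let $z$ be the point minimizing $\sum_id(z,x_i)$. For (\ref{two}), let $z$ be the given point. In both cases the directions from $z$ to those $x_i$ which differ from $z$ make angles at least $2\pi/3$ with each other. Let $t_i$ be the coordinate along the geodesic from $z$ to $x_i$, with $t_i(z)=0$. Since $r\geq2$, the half-plane $\{t_j\geq r\}$ is seen from $z$ at an angle less than $\pi/3$. Hence it lies in $\{t_i\leq0\}$ for $i\neq j$.

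Suppose that all the $x_i$ are connected. Then each $x_i$ with $d(z,x_i)>r+D$ is joined to $\{t_i\leq r+D\}$ by an open path inside $\{t_i\geq r\}$. By (\ref{decouple}) the probability of this is at most $C$ times the product of the individual probabilities. By (\ref{hit}) and (\ref{shift}) these are at most $C\tau(x_i,z)$. For the other indices $\tau(x_i,z)\geq c$. Both inequalities follow.
\end{proof}

\begin{lemma}\label{moment}
For $\beta\in[\beta_0,\beta_1]$ we have $\phi^f[|K_x|^2]\leq C\chi^3$. If $\beta_*\leq\beta_c$, then $\chi(\beta)\to\infty$ as $\beta\uparrow\beta_*$.
\end{lemma}

\begin{proof}
Put $\chi_\Lambda=\max_x\phi_\Lambda[|K_x|]$. Summing (\ref{three}) gives $\phi_\Lambda[|K_x|^2]\leq C\chi_\Lambda^3$, and the first claim follows as $\Lambda\uparrow G$. The last factor in (\ref{cluster}) decreases with $\beta$, so
\[
0\leq\frac{d}{d\beta}\phi_\Lambda[|K_x|]\leq C\phi_\Lambda[|K_x|^2]\leq C\chi_\Lambda^3 .
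\]
The functions $\chi_\Lambda^{-2}$ are thus uniformly Lipschitz on $[\beta_0,\beta_1]$, and their limit $\chi^{-2}$ is continuous. It vanishes on $(\beta_*,\beta_1]$, which is nonempty if $\beta_*\leq\beta_c$.
\end{proof}

\section{Flux lines}

\subsection{Flows}

The representation below is classical; see \cite[Chapter 9]{G}, and \cite{ZMED} for the coupling. Consider a finite graph with arbitrarily oriented edges and with random-cluster measure $\phi$. A \textbf{flow} is any function $f$ from the edges to $\mathbb{Z}_Q$. Its \textbf{sources} are the vertices where its divergence $\partial f$ is nonzero. Let $|f|$ be the number of edges in its support, and $|\partial f|$ the number of its sources. For $h\in[0,1]$ put
\[
\cZ_h=\sum_f\lambda^{|f|}h^{|\partial f|}.
\]
Up to an explicit factor, this is the Potts partition function in a magnetic field of order $h$. The sum $\cZ_0$ runs over the flows without sources.

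The number of flows supported in $\omega$ with a prescribed divergence is $Q^{b(\omega)}$ if this divergence sums to zero on each cluster, and is $0$ otherwise. Give each pair $(f,\omega)$ with $\mathrm{supp}\,f\subset\omega$ the mass
\begin{equation}\label{pair}
\cZ_0^{-1}\lambda^{|\omega|}(1-\lambda)^{\#\{\text{closed edges}\}}.
\end{equation}
Summing over $\omega$ gives $\lambda^{|f|}/\cZ_0$. Since $\lambda/(1-\lambda)=v/Q$, summing over the flows with a prescribed divergence gives $\phi(\omega)$ or $0$. Consequently
\begin{equation}\label{field}
\frac{\cZ_h}{\cZ_0}=\phi\Big[\prod_{\text{clusters }K}F_h(|K|)\Big],\qquad
F_h(k)=\frac{(1+(Q-1)h)^k+(Q-1)(1-h)^k}{Q}.
\end{equation}

For a subgraph $X$ set
\[
Y(X)=(1-\lambda)^{-|\bar E(X)|}\,\phi\big(\bar E(X)\text{ is closed}\big).
\]
By (\ref{pair}), this is the factor by which $\cZ_0$ changes when the edges $\bar E(X)$ are deleted. We have
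\begin{equation}\label{super}
Y(X\cup X')\geq Y(X)\,Y(X'),\qquad Y(X)\geq e^{-\beta|\bar E(X)|}.
\end{equation}
For the first inequality, apply the FKG inequality to the disjoint sets $\bar E(X)$ and $\bar E(X')\smallsetminus\bar E(X)$, and note that deleting more edges decreases $\cZ_0$. The second holds because each edge is closed with conditional probability at least $e^{-\beta}$.

A \textbf{polymer} is a pair $(T,S)$, where $T$ is a connected subgraph and $S$ is a nonempty set of its vertices. Let $n(T,S)$ count the flows with support $E(T)$ and set of sources $S$, and put
\[
w(T,S)=n(T,S)\,\lambda^{|E(T)|}h^{|S|}\,Y(T).
\]
Classify the flows by those components of their support which contain sources. Then (\ref{super}) gives
\begin{equation}\label{gas}
\frac{\cZ_h}{\cZ_0}\geq\sum_{\{(T_i,S_i)\}}\ \prod_iw(T_i,S_i),
\end{equation}
where the sum is over unordered families of vertex-disjoint polymers. The weights $w$ involve only the measure $\phi$ in zero field.

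\subsection{A single flux line}

For the rest of Section 4 we \textit{assume that $\beta_*\leq\beta_c$}. We take $\beta<\beta_*$ so close to $\beta_*$ that $\chi=\chi(\beta)$ is large, as Lemma \ref{moment} allows. The constants do not depend on $\beta$.

Let $X$ be a finite connected subgraph with two distinct marked vertices $y,y'$. Let $n(X;y,y')$ count the flows with support $E(X)$ and divergence $a(\mathbf{1}_y-\mathbf{1}_{y'})$. By inclusion--exclusion over the support, it is the same for all $a\neq0$. Put
\[
\nu(X;y,y')=n(X;y,y')\,\lambda^{|E(X)|}\,Y(X),
\]
where $Y$ is computed with $\phi^f_\beta$. We write $\nu_\Lambda$ if it is computed with $\phi_\Lambda$.

\begin{definition}
A \textbf{link} from $\gamma$ to $\gamma'$ is a tuple $(\gamma,y,X,y',\gamma')$ in which $\gamma,\gamma'$ are separated ports of the vertex set of $X$, while $y$ and $y'$ are vertices of $X$ nearest in the graph distance to $\gamma o$ and $\gamma'o$ respectively. Its weight is $\nu(X;y,y')$, and its size is $|X|$.
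\end{definition}

Here $y\in\gamma B$ and $y'\in\gamma'B$, so $y\neq y'$. Reversal and translation of links preserve their weights.

\begin{lemma}\label{line}
There is a constant $C_0$ such that, with $\ell=C_0\chi$, the links starting at $1$ and of size at most $\ell$ have total weight $W\geq c\chi$.
\end{lemma}

\begin{proof}
Sum over the $\Gamma$-orbits of finite connected subgraphs $K$. The sum of $\phi^f(K)|K|^2$ equals the sum of $\phi^f[|K_x|]$ over the orbits of vertices, so it is at least $\chi$. The sum of $\phi^f(K)|K|$ is the number of these orbits. The translates of $K$ which have the port $1$ correspond bijectively to the ports of $K$. Thus part 1 of Lemma \ref{ports} gives
\begin{align}
\sum_{K:\ 1\text{ is a port of }K}\phi^f(K)\,|K|&\geq c\chi,\label{oneport}\\
\sum_{\gamma'}\ \sum_{K:\ 1,\gamma'\text{ are separated ports of }K}\phi^f(K)&\geq c\chi-C.\label{twoports}
\end{align}

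In a finite $\Lambda$, restrict (\ref{pair}) to the flows with $\partial f=\mathbf{1}_y-\mathbf{1}_{y'}$. The marginal of $\omega$ is $\phi_\Lambda$ restricted to $\{y\lr y'\}$. The component $X$ of $\mathrm{supp}\,f$ containing $y$ also contains $y'$, and its marginal is $\nu_\Lambda(X;y,y')$. Given $K_y=K$, the law $P_K$ of $X$ depends only on $K,y,y'$. Letting $\Lambda\uparrow G$ we get
\[
\nu(X;y,y')\geq\sum_{K\ni y,y'}\phi^f(K)\,P_K(X).
\]
For each term of (\ref{twoports}) choose vertices $y,y'$ of $K$ nearest to $o$ and $\gamma'o$. Every connected $X\subset K$ containing them defines a link. Hence the links of all sizes starting at $1$ have total weight at least $c\chi-C$.

It remains to show that for every $y$
\begin{equation}\label{length}
\sum_{y'}\sum_X\nu(X;y,y')\,|X|\leq C\chi^2 .
\end{equation}
Indeed, $y\in B$, and $y'$ leaves a bounded number of choices for $\gamma'$. So by (\ref{length}) the links of size greater than $\ell$ weigh at most $C\chi/C_0$, and it suffices to take $C_0$ large.

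To prove (\ref{length}) we show that a flux line $X$ lies in a cluster of mean size at least $c|X|\chi$. Condition on $X$ in the coupling above, with $X$ far from the boundary of $\Lambda$. The edges of $\bar E(X)\smallsetminus E(X)$ are open independently with probability $\lambda$. Independently of them, the edges outside $\bar E(X)$ have the law $\phi_\Lambda(\cdot\mid\bar E(X)\text{ closed})$. By (\ref{cluster}) and the FKG inequality, if $K$ has no vertex in $X$, then
\[
\phi_\Lambda\big(K\mid\bar E(X)\text{ closed}\big)\geq\phi_\Lambda(K).
\]
Let $\gamma$ be one of the elements given for $X$ by part 2 of Lemma \ref{ports}. A subgraph $K$ with the port $\gamma$ has its vertices in $\gamma H$, so it avoids $X$, and it meets $\gamma B$. A bounded number of open edges join all of $\gamma B$ to $X$. Therefore
\[
\mathbb{E}\big[\#\{\text{vertices of }K_y\text{ in }\gamma H\}\mid X\big]\geq c\sum_{K:\ \gamma\text{ is a port of }K}\phi_\Lambda(K)\,|K| .
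\]
There are at least $c|X|$ such disjoint half-planes $\gamma H$. Sum over them, and over $X$ and $y'$, and let $\Lambda\uparrow G$. Fatou's lemma and (\ref{oneport}) give
\[
\phi^f[|K_y|^2]\geq c\chi\sum_{y'}\sum_X\nu(X;y,y')\,|X| .
\]
The left side is at most $C\chi^3$ by Lemma \ref{moment}, which proves (\ref{length}).
\end{proof}

From now on all links have size at most $\ell$. Up to translation there are finitely many of them.

\subsection{A tree of flux lines}

\textbf{Construction.} Let $M=24$, and let $\pi_0$ be a finite connected subgraph of $\pi$ containing $go,\dots,g^Mo$. We regard each $\eta\in\Gamma$ as a \textbf{junction}, with the \textbf{slots} $\eta g,\dots,\eta g^M$ and the \textbf{body} $\eta(\pi_0\cup gB\cup\dots\cup g^MB)$.

For $J\geq1$ fix an abstract tree $\mathcal{T}$ with $J$ inner nodes, all of degree $3$. It has $J+2$ leaves and $2J+1$ edges. A \textbf{realization} of $\mathcal{T}$ consists of
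\begin{itemize}
\item a junction $\eta_i$ for each node $i$;
\item a slot $\gamma_{ij}$ of $\eta_i$ for each neighbor $j$ of $i$, different for different $j$;
\item a link $(\gamma_{ij},y_{ij},X_{ij},y_{ji},\gamma_{ji})$ for each edge $ij$.
\end{itemize}
Its weight is the product of the weights of its links.

For an inner node $i$, take $\eta_i\pi_0$ together with shortest paths from $\gamma_{ij}o$ to $y_{ij}$, for the three neighbors $j$. The $j$-th path has its vertices in $\gamma_{ij}B$ and meets $X_{ij}$ only at $y_{ij}$. By (\ref{slots}), and because $\eta_i\pi\subset\gamma_{ij}U$, each $y_{ij}$ has degree one in this connected graph. So the graph contains a tree $P_i$ whose leaves are exactly the three vertices $y_{ij}$. We choose it by a $\Gamma$-invariant rule, and call its vertex of degree $3$ its center.

Let $T$ be the union of all the $P_i$ and $X_{ij}$. Let $S$ consist of the vertices $y_{ij}$ for which $i$ is a leaf. $\blacksquare$

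\begin{lemma}\label{tree}
The pieces $P_i$ and $X_{ij}$ are vertex-disjoint, except that $P_i$ and $X_{ij}$ share the vertex $y_{ij}$. A given pair $(T,S)$ comes from at most $C^J$ realizations. If $Q\geq3$, then
\begin{equation}\label{count}
n(T,S)\geq\prod_{ij}n(X_{ij};y_{ij},y_{ji}).
\end{equation}
\end{lemma}

\begin{proof}
All inclusions here refer to vertex sets. For neighbors $i,j$, let $T_{ij}$ be the union of $X_{ij}$ and of all pieces on the side of $j$. We show by induction from the leaves that $T_{ij}\subset\gamma_{ij}H$, and that its pieces other than $X_{ij}$ avoid $\gamma_{ij}B$.

We have $X_{ij}\subset\gamma_{ij}H$ by the definition of a port. Let $j$ be an inner node. For its neighbors $k\neq i$ we know that $T_{jk}\subset\gamma_{jk}H$. By (\ref{slots}) the sets $\gamma_{jk}(H\cup B)$ lie in $\gamma_{ji}U$, as does $\eta_j\pi_0$. Hence $P_j$ and these $T_{jk}$ lie in $\gamma_{ji}(U\cup B)$. This set is disjoint from $\gamma_{ij}(U\cup B)$, because the two ports are separated. The induction is complete.

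At an inner node $i$ the three branches $T_{ij}$ thus lie in disjoint half-planes $\gamma_{ij}H$. The tree $P_i$ enters $\gamma_{ij}H$ only along the chosen path in $\gamma_{ij}B$, so it meets $T_{ij}$ only at $y_{ij}$. This proves the first claim.

It follows that the centers are exactly the vertices $z$ such that three components of $T\smallsetminus z$ meet $S$. Among the centers and the points of $S$, two correspond to neighbors in $\mathcal{T}$ if and only if a path in $T$ joins them without visiting another center. So $(T,S)$ determines the labelling of these points by the nodes of $\mathcal{T}$ up to an automorphism of $\mathcal{T}$, and there are at most $C^J$ automorphisms. Given the point labelled $i$, there is a bounded number of choices for $\eta_i$, its slots, the vertices $y_{ij}$ and the tree $P_i$. Removing the edges of all the $P_i$ then recovers the $X_{ij}$. This proves the second claim.

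Finally, for $Q\geq3$ every nonzero element of $\mathbb{Z}_Q$ is a sum of two nonzero elements. Hence $\mathcal{T}$ carries a flow which is nonzero on every edge and has no source at an inner node. Send its values along the legs of the trees $P_i$. On each $X_{ij}$ use any of the $n(X_{ij};y_{ij},y_{ji})$ flows carrying the required value from $y_{ij}$ to $y_{ji}$. This gives distinct flows with support $E(T)$ and sources $S$, and proves (\ref{count}).
\end{proof}

Inequality (\ref{count}) is the only place where $Q\geq3$ is used.

\subsection{A gas of trees}

Let $\Delta_n(\beta')$ denote $\log(\cZ_h/\cZ_0)$ for the graph $G_n$ at inverse temperature $\beta'$.

\begin{lemma}\label{pressure}
There is a constant $C_1$ such that, for $h=C_1\chi^{-2}$ and all large $n$,
\[
\Delta_n(\beta-1/\ell)\geq c\,hN_n .
\]
\end{lemma}

\begin{proof}
Write $N=N_n$ and $\beta'=\beta-1/\ell$. We fix $J$ and take $n$ large depending on $J$ and $\beta$. Since $\chi$ is large, a link and the bodies of two junctions together have at most $2\ell$ vertices. Hence the connected graph $T$ of a realization has at most $6J\ell$ vertices, and it projects injectively to $G_n$.

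Passing from $\beta$ to $\beta'$ changes $\lambda$ by at most $C/\ell$, and increases the probability that given edges are closed. So the weight of each link decreases by at most a constant factor. Since $\beta'<\beta_c$, the weights computed in $G_n$ at $\beta'$ converge to those computed in $G$. By (\ref{super}) and (\ref{count}), the polymer of a realization therefore satisfies, in $G_n$ at $\beta'$,
\begin{equation}\label{weight}
w(T,S)\geq c^Jh^{J+2}\times(\text{the weight of the realization}).
\end{equation}

We now consider junctions, links and realizations modulo $\Gamma_n$, so that there are $N$ junctions. Let $O\subset V_n$ be any set with $|O|\leq N/(8\ell)$. We claim that the realizations whose graph $T$ avoids $O$ have total weight at least $\frac N4(3W)^{2J+1}$.

An \textbf{arrow} consists of an initial and a final junction, a slot of each, and a link from the first slot to the second. Its weight is that of the link. The arrows leaving a junction through a given slot have total weight $MW$. So all arrows together have weight $M^2WN$.

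Discard the arrows whose link or whose two bodies meet $O$. The group $\Gamma/\Gamma_n$ acts freely on vertices and on arrows. Among the $N$ translates of an arrow, at most $2\ell|O|\leq N/4$ are thus discarded. The remaining weight is at least $\frac34M^2WN$.

Next, as long as some junction has outgoing weight less than $\frac14M^2W$, delete it together with the arrows entering and leaving it. The remaining set of arrows is always invariant under reversal, so one deletion removes weight at most $\frac12M^2W$. At the end the weight is at least $\frac14M^2WN$, and hence at least $N/4$ junctions survive. Each has outgoing weight at least $\frac14M^2W=144W$, while one slot carries at most $24W$. Since $2\cdot24+22\cdot3<144$, at least three of its slots carry weight at least $3W$ each.

Place an inner node of $\mathcal{T}$ at a surviving junction and proceed outwards along surviving arrows, always leaving through such slots. At each later inner node at least two of them differ from the slot of arrival. Each edge of $\mathcal{T}$ contributes a factor at least $3W$, and the claim follows.

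By (\ref{weight}) and Lemmas \ref{line} and \ref{tree}, the polymers with at most $6J\ell$ vertices which avoid $O$ have total weight at least
\[
Nh^2(c_1h\chi^2)^J,
\]
where $c_1>0$ is a constant. Take $C_1=e^2/c_1$ and $J\geq2\log(1/h)$. Then this weight is at least $Ne^J$.

Choose $m=\lfloor N/(48J\ell^2)\rfloor$ such polymers one after another, each avoiding the set $O$ of the vertices of the previous ones. The condition $|O|\leq N/(8\ell)$ holds throughout. By (\ref{gas}),
\[
\frac{\cZ_h}{\cZ_0}\geq\frac{(Ne^J)^m}{m!}\geq e^{mJ}.
\]
For large $n$ we have $mJ\geq N/(96\ell^2)\geq c\,hN$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Part 1]
Suppose that $\beta_*\leq\beta_c$, and take $\beta,\ell,h$ as in Section 4. We bound $\Delta_n$ from above. By (\ref{field}),
\[
\Delta_n=\log\phi_n[e^\Psi],\qquad\Psi(\omega)=\sum_{\text{clusters }K}\log F_h(|K|).
\]
Here $F_h(k)=\mathbb{E}(1+h\xi)^k$, where $\xi$ is a centered variable with values $-1$ and $Q-1$. So $F_h(1)=1$ and $F_h(k+k')\geq F_h(k)F_h(k')$, and hence $\Psi$ is nonnegative and increasing. Also $\log F_h(k)\leq Qhk$, and $\log F_h(k)\leq(Qhk)^2$ by Hoeffding's lemma. Let $L_s$ be the number of vertices in clusters of size greater than $s$. Then
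\[
0\leq\Delta_n\leq Qh|V_n|,\qquad\Psi\leq QhL_s+Q^2h^2s|V_n| .
\]

Let $\tilde\phi_n$ be the probability measure proportional to $e^\Psi\phi_n$. It dominates $\phi_n$ by the FKG inequality, and $\Delta_n\leq\tilde\phi_n[\Psi]$ by Jensen's inequality. The derivative of $\Delta_n$ in the inverse temperature is
\[
\Delta_n'=\frac{v+1}{v}\Big(\tilde\phi_n[|\omega|]-\phi_n[|\omega|]\Big)\geq0 .
\]
Opening one edge raises $L_s$ by at most $2s$, so $2s|\omega|-L_s$ is increasing. Therefore $\tilde\phi_n[L_s]\leq\phi_n[L_s]+2s\Delta_n'$, and at every temperature
\[
\Delta_n\leq Qh\,\phi_n[L_s]+2Qhs\,\Delta_n'+Q^2h^2s|V_n| .
\]
Average this over the interval $[\beta-1/\ell,\beta]$. Both $\Delta_n$ and $\phi_n[L_s]$ increase on it, and the average of $\Delta_n'$ is at most $Qh\ell|V_n|$. We obtain
\[
\Delta_n(\beta-1/\ell)\leq Qh\,\phi_{n,\beta}[L_s]+3Q^2h^2s\ell\,|V_n| .
\]
Compare with Lemma \ref{pressure}, divide by $hN_n$, and let $n\to\infty$. Since $\phi_{n,\beta}$ converges locally to $\phi^f_\beta$, and $h\ell\leq C/\chi$,
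\[
c\leq C\max_x\phi^f_{\beta_*}(|K_x|>s)+\frac{Cs}{\chi(\beta)} .
\]
As $\beta\uparrow\beta_*$ the last term vanishes, by Lemma \ref{moment}. The number $\beta_*$ does not exceed the free percolation threshold. So by Theorem \ref{hjl} the first term vanishes as $s\to\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Part 2]
Suppose that $m^*(\beta_c)=0$. Then $\phi^w_{\beta_c}=\phi^f_{\beta_c}$, and this measure has finite susceptibility by part 1. Moreover, $\phi^w_\beta$ is admissible for $\beta\in[\beta_c,\beta_1]$. So $\tau_\beta(x,y)=\phi^w_\beta(x\lr y)$ satisfies (\ref{two}), with a constant $C_2$. Choose $\rho>2D$ such that at $\beta=\beta_c$
\begin{equation}\label{small}
C_2\max_x\sum_{y:\ |d(x,y)-\rho|\leq2D}\tau_\beta(x,y)<\frac12 .
\end{equation}
For every $s$, the number $\tau_\beta(x,y)$ is at most the probability of the local event $\{x\lr y\}\cup\{|K_x|>s\}$. This probability is right-continuous in $\beta$, and at $\beta_c$ it tends to $\tau_{\beta_c}(x,y)$ as $s\to\infty$. Hence (\ref{small}) also holds at some $\beta\in(\beta_c,\beta_1]$.

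For this $\beta$ put $\Sigma_L=\max_x\sum_{y:\,d(x,y)\leq L}\tau_\beta(x,y)$. When $d(x,y)>\rho$, apply (\ref{two}) at the point of $[x,y]$ at distance $\rho$ from $x$. This gives $\Sigma_L\leq C(\rho)+\frac12\Sigma_L$. Thus $\Sigma_L$ is bounded in $L$, and $\phi^w_\beta$ has no infinite cluster. This contradicts $\beta>\beta_c$.
\end{proof}

\begin{proof}[Part 3]
Let $\beta\in[\beta_c,\beta_*)$. Since $m^*(\beta)>0$, the $Q+1$ states have different one-site marginals. Their purity follows by a standard argument. The state $\langle\cdot\rangle^a_\beta$ is obtained from $\phi^w_\beta$ by giving the spin $a$ to the infinite clusters and independent uniform spins to the finite ones. The state $\langle\cdot\rangle^f_\beta$ is obtained in the same way from $\phi^f_\beta$, which has only finite clusters.

Given $\omega$, a tail event of the spins has probability $0$ or $1$, by Kolmogorov's law. If one edge of $\omega$ is changed, the two spin configurations can be coupled to differ at finitely many sites. So this conditional probability is a tail function of $\omega$, and is almost surely constant. Each of the $Q+1$ states is therefore tail trivial, that is, pure.
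\end{proof}

\begin{thebibliography}{DGHMT}

\bibitem[AN]{AN} M. Aizenman, C. M. Newman, Tree graph inequalities and critical behavior in percolation models, J. Stat. Phys. 36 (1984), 107--143.

\bibitem[A]{A} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, Ann. of Math. 125 (1987), 495--536.

\bibitem[BLPS]{BLPS} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Group-invariant percolation on graphs, Geom. Funct. Anal. 9 (1999), 29--66.

\bibitem[BS]{BS} I. Benjamini, O. Schramm, Percolation in the hyperbolic plane, J. Amer. Math. Soc. 14 (2001), 487--507.

\bibitem[BC]{BC} M. Biskup, L. Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, Comm. Math. Phys. 238 (2003), 53--93.

\bibitem[CCST]{CCST} J. T. Chayes, L. Chayes, J. P. Sethna, D. J. Thouless, A mean field spin glass with short-range interactions, Comm. Math. Phys. 106 (1986), 41--89.

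\bibitem[DCL]{DCL} M. D'Achille, L. Coquille, A. Le Ny, Extremal Ising Gibbs states on Lobachevsky lattices, arXiv:2504.19553.

\bibitem[DZ]{DZ} N. Delfosse, G. Z\'emor, A homological upper bound on critical probabilities for hyperbolic percolation, Ann. Inst. Henri Poincar\'e D 3 (2016), 139--161.

\bibitem[DGHMT]{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 1363--1413.

\bibitem[DST]{DST} H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\leq q\leq4$, Comm. Math. Phys. 349 (2017), 47--107.

\bibitem[GRS]{GRS} D. Gandolfo, J. Ruiz, S. Shlosman, A manifold of pure Gibbs states of the Ising model on the Lobachevsky plane, Comm. Math. Phys. 334 (2015), 313--330; arXiv:1310.5898.

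\bibitem[GKUN]{GKUN} A. Gendiar, R. Krcmar, K. Ueda, T. Nishino, Phase transition of clock models on hyperbolic lattice studied by corner transfer matrix renormalization group method, arXiv:0801.0836.

\bibitem[GL]{GL} S. Gou\"ezel, S. P. Lalley, Random walks on co-compact Fuchsian groups, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 129--173.

\bibitem[G]{G} G. Grimmett, \textit{The Random-Cluster Model}, Springer, 2006.

\bibitem[Ha]{Ha} O. H\"aggstr\"om, The random-cluster model on a homogeneous tree, Probab. Theory Related Fields 104 (1996), 231--253.

\bibitem[HJL]{HJL} O. H\"aggstr\"om, J. Jonasson, R. Lyons, Explicit isoperimetric constants and phase transitions in the random-cluster model, Ann. Probab. 30 (2002), 443--473.

\bibitem[H1]{H1} T. Hutchcroft, Percolation on hyperbolic graphs, Geom. Funct. Anal. 29 (2019), 766--810.

\bibitem[H2]{H2} T. Hutchcroft, Continuity of the Ising phase transition on nonamenable groups, Comm. Math. Phys. 404 (2023), 227--286.

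\bibitem[J]{J} J. Jonasson, The random cluster model on a general graph and a phase transition characterization of nonamenability, Stochastic Process. Appl. 79 (1999), 335--354.

\bibitem[KS]{KS} R. Koteck\'y, S. Shlosman, First-order phase transitions in large entropy lattice models, Comm. Math. Phys. 83 (1982), 493--515.

\bibitem[La]{La} S. P. Lalley, Percolation clusters in hyperbolic tessellations, Geom. Funct. Anal. 11 (2001), 971--1030.

\bibitem[Ly]{Ly} R. Lyons, Phase transitions on nonamenable graphs, J. Math. Phys. 41 (2000), 1099--1126.

\bibitem[Sc]{Sc} R. H. Schonmann, Mean-field criticality for percolation on planar non-amenable graphs, Comm. Math. Phys. 225 (2002), 453--463.

\bibitem[SS]{SS} C. M. Series, Ya. G. Sinai, Ising models on the Lobachevsky plane, Comm. Math. Phys. 128 (1990), 63--76.

\bibitem[V]{V} J. Vereecke, Uncountably many extremal Series--Sinai states for the Ising model on Lobachevsky lattices, arXiv:2607.08632.

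\bibitem[ZMED]{ZMED} L. Zhang, M. Michel, E. M. El\c{c}i, Y. Deng, Loop-cluster coupling and algorithm for classical statistical models, Phys. Rev. Lett. 125 (2020), 200603.

\end{thebibliography}

\end{document}
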